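\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title[Brieskorn spheres, spin balls and contractible manifolds]{Brieskorn spheres bounding spin rational balls and contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Akbulut and Larson showed that the Brieskorn spheres $\Sigma(2,4n+1,12n+5)$ and $\Sigma(3,3n+1,12n+5)$ bound rational homology balls, and that for odd $n$ they bound no integral homology ball. We study the even case, which their theorem leaves open. We prove that $\Sigma(2,9,29)$, the first even member of the first family, bounds a contractible 4-manifold and embeds smoothly in $S^4$. This sphere is not on the classical lists of Casson--Harer, Stern, Fintushel--Stern and Fickle. The contractible manifold is a genus three handlebody bundle over the circle with one 2-handle attached. We also show that a member of either family, or of \c{S}avk's companion families, bounds a spin rational homology ball exactly when its Rokhlin invariant vanishes.
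\end{abstract}
\maketitle

\section{Introduction}\label{intro}

It is an old problem to decide which Brieskorn spheres $\Sigma(p,q,r)$ bound smooth integral homology balls. The known examples date from around 1980. They are the families of Casson and Harer \cite{CH} and of Stern \cite{Stern}, together with the isolated cases
\begin{gather*}
\Sigma(2,3,13),\quad \Sigma(2,3,25),\quad \Sigma(2,7,19),\\
\Sigma(3,5,19),\quad \Sigma(2,7,47),\quad \Sigma(3,5,49);
\end{gather*}
see \cite{AK}, \cite{FS81} and \cite{Fickle}. Fintushel and Stern \cite{FS84} discovered that $\Sigma(2,3,7)$ bounds a rational homology ball although its Rokhlin invariant $\mu$ is 1. Akbulut and Larson \cite{AL} found infinitely many spheres with this behavior, and \c{S}avk \cite{Savk} found infinitely many more. Their four families can be written as two. For $n\in\Z$ put
\[
A_n=\Sigma(2,|4n+1|,|12n+5|),\qquad B_n=\Sigma(3,|3n+1|,|12n+5|).
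\]
The range $n\geq 1$ is that of \cite{AL} and the range $n\leq -2$ is that of \cite{Savk}. In between, $A_0=B_0=S^3$ and $A_{-1}=B_{-1}=\Sigma(2,3,7)$. These papers show that every $A_n$ and $B_n$ bounds a rational homology ball, and that $\mu=1$ when $n$ is odd. For even $n$ they leave open whether the ball can be taken to be integral, except for $n=0$ and $n=-2$, which are on the classical list. Our theorem addresses the even case.

\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item[(a)] The Brieskorn sphere $A_2=\Sigma(2,9,29)$ bounds a smooth compact contractible 4-manifold.
\item[(b)] For every $n\in\Z$, the spheres $A_n$ and $B_n$ bound rational homology balls with fundamental group $\Z/2$. These balls are spin when $n$ is even. When $n$ is odd, neither sphere bounds any spin rational homology ball.
\end{enumerate}
\end{theorem}

Part (a) is the main result. As far as we know, it is the first addition to the list of Brieskorn spheres bounding integral homology balls since the papers quoted above. It also shows that the hypothesis that $n$ is odd cannot be removed from the non-bounding statement of \cite{AL}. The balls constructed in \cite{AL} all need 3-handles, whereas the contractible manifold in (a) needs none.

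The theorem bears on the homology cobordism group $\Theta^3_\Z$. Akbulut and Larson asked which of their spheres are linearly independent there. By (a), one of them is zero. By (b), no invariant of spin rational homology cobordism, such as the involutive correction terms of \cite{HM}, can show that an even member is nonzero. (For the ordinary correction term, the spheres $\Sigma(2,q,r)$ with $d=0$ have recently been classified in \cite{HKNS}.) One would like to replace ``spin rational'' by ``integral'' throughout (b). We have not been able to prove or disprove this, and we give no new Brieskorn spheres with $\mu=1$.

\begin{question}
Do $A_n$ and $B_n$ bound integral homology balls for all even $n$? In particular, does $B_2=\Sigma(3,7,29)$?
\end{question}

Here is the plan of the proof. We keep the strategy of \cite{AL}: find a 3-manifold that bounds a homology $S^1\times D^3$, and reach the Brieskorn sphere from it by one integral surgery. In \cite{AL} and \cite{Savk} this 3-manifold is 0-surgery on a twist knot. Part (b) is a short refinement of that argument, using Kawauchi's twisted $I$-bundle \cite{Kawauchi}. For part (a) we use a different 3-manifold $M$, which turns out to be a genus three surface bundle over the circle. We show that $\pi_1M$ maps onto a free-by-cyclic group $F_3\rtimes\Z$. It follows that the monodromy extends over a handlebody, as in Casson and Gordon's work on fibered ribbon knots \cite{CG}. Both $M$ and the surgery to $\Sigma(2,9,29)$ are checked by direct calculation with fundamental groups. This occupies Section~\ref{proof}.

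In Section~\ref{handles} we describe a handle decomposition of the contractible manifold and deduce that $\Sigma(2,9,29)$ embeds in $S^4$. All manifolds are smooth, and we use the Poincar\'e conjecture \cite{MT} freely.

\section{Proof of Theorem 1}\label{proof}

We begin with two lemmas that produce 4-manifolds. The first sharpens \cite[Lemma 2]{AL}. Let $Y$ be 0-surgery on the figure-eight knot.

\begin{lemma}\label{spin}
Let $\Sigma$ be an integral homology sphere obtained by integral surgery on a knot in $Y$. Then $\Sigma$ bounds a rational homology ball $X$ with $\pi_1X=\Z/2$, and $X$ is spin if $\mu(\Sigma)=0$.
\end{lemma}

\begin{proof}
Let $\psi=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, and let $N$ be the non-orientable torus bundle with monodromy $\psi$. Its orientation double cover has monodromy $\psi^2=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, so it is $Y$. Let $C$ be the mapping cylinder of $Y\to N$. It is an orientable 4-manifold with boundary $Y$ and with the rational homology of a circle. Along $N$ we have $TC=TN\oplus\det TN$, so $w_2(C)=w_2(N)+w_1(N)^2$. This class vanishes on every closed 3-manifold by Wu's formula. Hence $C$ is spin.

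Form $X$ by attaching a 2-handle to $C$ along the surgery curve $\gamma$. Since $\Sigma$ is a homology sphere, $\gamma$ generates $H_1(Y)=\Z$. So in $\pi_1C=\Z^2\rtimes_\psi\Z$ it projects to $\pm2\in\Z$. Killing it kills $(\psi^2-1)\Z^2=\psi\Z^2=\Z^2$, and therefore $\pi_1X=\Z/2$. As $\partial X$ is connected and $b_1(X)=0$, duality gives $b_3(X)=0$. Then $\chi(X)=1$ gives $b_2(X)=0$.

Exactly one of the two spin structures on $Y$, say $\mathfrak s$, extends over the 2-handle. The trace of the surgery has signature zero, so $(Y,\mathfrak s)$ has Rokhlin invariant $8\mu(\Sigma)$ modulo 16. Both $S^3$ and $\Sigma(2,3,7)$ are integral surgeries on a meridian in $Y$. Applying the last observation to them shows that one spin structure on $Y$ has Rokhlin invariant 0 and the other has 8. The one that extends over $C$ has invariant 0, because $C$ has signature zero. So if $\mu(\Sigma)=0$, then $\mathfrak s$ extends over both $C$ and the handle.
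\end{proof}

The second lemma combines standard facts; compare \cite{CG}. Write $F_k$ for the free group of rank $k$.

\begin{lemma}\label{bundle}
Let $M$ be a closed orientable 3-manifold, let $k\geq1$, and let $\rho\colon\pi_1M\to F_k\rtimes\Z$ be an epimorphism. Suppose that $K=\rho^{-1}(F_k)$ is finitely generated and that $H_1(K)\cong\Z^{2k}$. Then $M$ bounds a bundle $V$ over the circle whose fiber is a handlebody of genus $k$, and $\pi_1M\to\pi_1V$ can be identified with $\rho$.
\end{lemma}

\begin{proof}
A nontrivial finitely generated normal subgroup of a nontrivial free product has finite index \cite{Baumslag}. Hence $\pi_1M$ is not a nontrivial free product. It is also not $\Z$, so $M$ is irreducible. By Stallings' fibration theorem \cite{Stallings}, $M$ fibers over the circle with fiber a closed orientable surface $S$ such that $\pi_1S=K$. The genus of $S$ is $k$.

Every epimorphism from the fundamental group of a closed orientable surface of genus $k$ onto $F_k$ is induced by an identification of the surface with the boundary of a handlebody (\cite{Jaco}; see also \cite{LR}). Let $H$ be such a handlebody for $\rho|_K$. The kernel of $\pi_1S\to\pi_1H$ is $\ker\rho$, which is normal in $\pi_1M$. So the monodromy preserves this kernel, and by Dehn's lemma it extends over $H$. Take $V$ to be the mapping torus of the extension. Then $\pi_1V=\pi_1M/\ker\rho$.
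\end{proof}

We now construct the 3-manifold to which Lemma~\ref{bundle} will be applied. Let $T$ be a torus with an open disk removed, with base point $*\in\partial T$. Choose a basis $x,y$ of $\pi_1(T,*)$ with $\partial T=xyx^{-1}y^{-1}$. Let $c_x$ and $c_y$ be simple closed curves that are freely homotopic to $x$ and $y$ and meet once.

Remove a neighborhood of $c_y\times\{\frac12\}$ from $T\times[0,1]$. What remains is homotopy equivalent to $T$ with a torus attached along $c_y$. Its fundamental group is $\langle x,y,m\mid my=ym\rangle$, where $x,y$ lie in the bottom copy of $T$ and $m$ is a meridian. With $m$ suitably oriented, the corresponding loops in the top copy of $T$ are $xm$ and $y$. Given coprime integers $a$ and $b\geq0$, glue in a solid torus so as to kill $m^by^{-a}$. We call the result the \emph{layer} $y^{a/b}$. The filling collapses $\langle m,y\rangle$ to a cyclic group with generator $h$, where $y=h^b$ and $m=h^a$. The layer $x^{a/b}$ is defined in the same way from $c_x$. The effect of a layer on the fundamental group is therefore as follows:
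\[
\begin{array}{c|c|c}
\text{layer}&\text{new generator and relation}&\text{top copies of }x,y\\ \hline
y^{a/b}& h,\quad y=h^b&(xh^a,\ y)\\
x^{a/b}& h,\quad x=h^b&(x,\ yh^a)
\end{array}
\]
If $b=1$, the new generator can be eliminated, and the layer just performs a substitution. The layer $y^0$ is the product $T\times[0,1]$. The layer $y^{1/0}$ is obtained from it by integral surgery on $c_y$.

Let $\iota$ be a diffeomorphism of $T$ that fixes $\partial T$ pointwise and induces
\[
x\mapsto xyx^{-1}y^{-1}x^{-1},\qquad y\mapsto xy^{-1}x^{-1}.
\]
This automorphism inverts both generators and then conjugates by $xy$. It fixes $xyx^{-1}y^{-1}$, so $\iota$ exists by Nielsen's theorem. Stack the eight layers
\begin{equation}\label{layers}
y^{-1/2},\quad x^{2},\quad y^{-4},\quad x^{1/2},\quad y^{-4},\quad x^{-2},\quad y^{0},\quad x^{1/2}
\end{equation}
from bottom to top, and glue the bottom copy of $T$ to the top copy by $\iota$. Fill the boundary torus so as to kill the circle swept out by $*$. This gives a closed orientable 3-manifold $M$.

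Let $\gamma\subset M$ be the curve $c_y$ in the seventh layer. Let $M'$ be the manifold obtained in the same way with $y^{1/0}$ as the seventh layer. Thus $M'$ is an integral surgery on $\gamma$.

Write $(x_i,y_i)$ for the copies of $x,y$ at the top of the $i$th layer, and $(x_0,y_0)$ for those at the bottom of the stack. Call the new generators of the first, fourth and eighth layers $s$, $h$ and $g$. By van Kampen's theorem, the first six layers contribute
\begin{equation}\label{six}
\begin{gathered}
y_0=s^2,\qquad x_1=x_0s^{-1},\qquad y_2=y_0x_1^2,\qquad x_3=x_1y_2^{-4},\\
x_3=h^2,\qquad y_4=y_2h,\qquad x_6=h^2y_4^{-4},\qquad y_6=y_4x_6^{-2}.
\end{gathered}
\end{equation}
The last layer and the gluing contribute
\begin{equation}\label{close}
\begin{gathered}
x_7=x_8=g^2,\qquad y_8=y_7g,\\
x_0=x_8y_8x_8^{-1}y_8^{-1}x_8^{-1},\qquad y_0=x_8y_8^{-1}x_8^{-1}.
\end{gathered}
\end{equation}
The seventh layer contributes $(x_7,y_7)=(x_6,y_6)$ in $M$. In $M'$ it contributes $y_6=y_7=1$, and $x_7$ is a new generator. These are complete sets of relations for $\pi_1M$ and $\pi_1M'$.

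\begin{proposition}\label{brieskorn}
Up to orientation, $M'$ is diffeomorphic to $\Sigma(2,9,29)$.
\end{proposition}

\begin{proof}
Since $y_7=1$, the relations \eqref{close} give $y_8=g$, $x_0=g^{-2}$ and $y_0=g^{-1}$. Then \eqref{six} gives, in turn,
\[
g=s^{-2},\quad x_0=s^4,\quad x_1=s^3,\quad y_2=s^8,\quad x_3=s^{-29},\quad y_4=s^8h.
\]
Put $v=x_6$. The relation $y_6=1$ says $y_4=v^2$, and then $v=h^2y_4^{-4}$ says $h^2=v^9$. Hence
\[
\pi_1M'=\langle s,h,v\mid s^{-29}=h^2=v^9,\ \ s^8h=v^2\rangle .
\]
The element $z=h^2$ is central. Put $q_1=v^{-2}$, $q_2=s^8$ and $q_3=h$, so that $v=q_1^4z$ and $s=q_2^{11}z^3$. In these generators the presentation becomes
\[
\langle q_1,q_2,q_3,z\mid z\text{ central},\ \ q_1^9z^2=q_2^{29}z^8=q_3^2z^{-1}=q_1q_2q_3=1\rangle .
\]
This is the group of the Seifert manifold over $S^2$ with invariants $(9,2)$, $(29,8)$, $(2,-1)$. Since
\[
\frac29+\frac8{29}-\frac12=-\frac1{2\cdot9\cdot29},
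\]
that manifold is $\pm\Sigma(2,9,29)$. The group is not cyclic and has nontrivial center, so $M'$ is irreducible. By Scott's theorem \cite{Scott}, a closed orientable irreducible 3-manifold with the same infinite fundamental group as a Seifert manifold is homeomorphic to it.
\end{proof}

\begin{proposition}\label{fill}
The manifold $M$ bounds a genus three handlebody bundle $V$ over the circle, with
\[
\pi_1V=\langle g,\sigma\mid \sigma_0\sigma_3=\sigma_2\rangle,\qquad\text{where }\sigma_i=g^i\sigma g^{-i}.
\]
The knot $\gamma$ represents the conjugacy class of $\sigma^2g^{-1}$.
\end{proposition}

\begin{proof}
In $\pi_1M$ replace the generator $s$ by $\sigma=g^{-2}s^{-1}g^2$. As $y_0=s^2$ and $x_8=g^2$, the last relation in \eqref{close} says that $y_8=\sigma^2$. Using $x_6=g^2$ and working backwards, we get
\[
y_6=\sigma^2g^{-1},\qquad y_4=\sigma^2g^3 .
\]
Note that $\gamma$ is freely homotopic to $y_6$. Working forwards, we get
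\begin{align*}
x_0&=g^2\sigma^2g^{-2}\sigma^{-2}g^{-2},\\
x_1&=x_0s^{-1}=g^2\sigma^2g^{-2}\sigma^{-1}g^{-2},\\
y_2&=s^2x_1^2=\sigma g^{-2}\sigma^{-1}g^{-2},\\
h&=y_2^{-1}y_4=g^2\sigma g^2\sigma g^3 .
\end{align*}
So $\pi_1M$ is generated by $g$ and $\sigma$. The two relations not yet used are $h^2=g^2y_4^4$ and $h^2=x_1y_2^{-4}$. Noting that $x_1y_2^{-1}=g^2\sigma$, we find
\begin{align*}
g^{-2}h^2&=\sigma_0\sigma_2\sigma_7\sigma_9\,g^{12},\\
y_4^4&=\sigma_0^2\sigma_3^2\sigma_6^2\sigma_9^2\,g^{12},\\
g^{-2}x_1y_2^{-4}&=\sigma\,(g^2\sigma g^2\sigma^{-1})^3
=\sigma_0\sigma_2\sigma_4^{-1}\sigma_6\sigma_8^{-1}\sigma_{10}\sigma_{12}^{-1}\,g^{12}.
\end{align*}
Equate the first line with each of the other two and cancel. In the second equation, also conjugate so as to lower the indices by 4. This shows that $\pi_1M$ has generators $g,\sigma$ and defining relations
\begin{align}
\sigma_0\sigma_3^2\sigma_6^2\sigma_9&=\sigma_2\sigma_7,\label{R1}\\
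\sigma_0\sigma_3\sigma_5\sigma_8&=\sigma_2\sigma_4^{-1}\sigma_6.\label{R2}
\end{align}

Let $G=\langle g,\sigma\mid\sigma_0\sigma_3=\sigma_2\rangle$. This is the semidirect product $F_3\rtimes\Z$ in which $F_3$ is free on $\sigma_0,\sigma_1,\sigma_2$ and $g$ acts by the automorphism
\[
\sigma_0\mapsto\sigma_1,\qquad \sigma_1\mapsto\sigma_2,\qquad \sigma_2\mapsto\sigma_0^{-1}\sigma_2 .
\]
In $G$ we have $\sigma_i\sigma_{i+3}=\sigma_{i+2}$ for every $i$. Therefore
\begin{gather*}
(\sigma_0\sigma_3)(\sigma_3\sigma_6)(\sigma_6\sigma_9)=\sigma_2\sigma_5\sigma_8=\sigma_2\sigma_7,\\
(\sigma_0\sigma_3)(\sigma_5\sigma_8)=\sigma_2\sigma_7=\sigma_2\sigma_4^{-1}\sigma_6 .
\end{gather*}
So \eqref{R1} and \eqref{R2} hold in $G$, and we obtain an epimorphism $\rho\colon\pi_1M\to G$.

It remains to check the other hypotheses of Lemma~\ref{bundle}. The group $K=\rho^{-1}(F_3)$ is generated by the $\sigma_i$, $i\in\Z$, subject to all index shifts of \eqref{R1} and \eqref{R2}. In \eqref{R2} the letters of lowest and highest index each occur once, so $\sigma_0,\dots,\sigma_7$ generate $K$. Abelianizing, $H_1(K)$ is the quotient of $\Z[t^{\pm1}]$ by the two polynomials
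\begin{align*}
1-t^2+2t^3+2t^6-t^7+t^9&=(1+t+t^2+t^3)\,\Delta,\\
1-t^2+t^3+t^4+t^5-t^6+t^8&=(1+t+t^2)\,\Delta,
\end{align*}
where $\Delta=1-t-t^2+3t^3-t^4-t^5+t^6$. The two cofactors generate the unit ideal. Hence $H_1(K)=\Z[t^{\pm1}]/(\Delta)\cong\Z^6$, and Lemma~\ref{bundle} applies with $k=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (a), let $W$ be obtained from $V$ by attaching a 2-handle along $\gamma$, with the framing that turns $M$ into $M'$. By Proposition~\ref{brieskorn}, $\partial W=\pm\Sigma(2,9,29)$. By Proposition~\ref{fill},
\[
\pi_1W=\langle g,\sigma\mid\sigma_0\sigma_3=\sigma_2,\ \ g=\sigma^2\rangle .
\]
The second relation makes all the $\sigma_i$ equal to $\sigma$, and the first then gives $\sigma=1$. So $W$ is simply connected. Since $\partial W$ is connected, it follows that $H_3(W)=0$ and that $H_2(W)$ is free. Finally $\chi(W)=\chi(V)+1=1$, so $H_2(W)=0$ and $W$ is contractible.

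For (b), every $A_n$ and $B_n$ is an integral surgery on a knot in $Y$. This is shown in the proof of \cite[Theorem 1]{AL} for $n\geq1$ and in the proof of \cite[Theorem 1.1]{Savk} for $n\leq-2$. The cases $n=0,-1$ were noted in the proof of Lemma~\ref{spin}. The same sources show that $\mu=1$ for odd $n$, which rules out a spin rational ball, and that $\mu=0$ for even $n\leq-2$. By Lemma~\ref{spin} it only remains to see that $\mu=0$ for even $n\geq2$.

The sphere $A_n$ bounds the negative definite star-shaped plumbing with central weight $-1$ and legs
\[
(-2),\qquad(-4,-n-1,-3),\qquad(-5,-2,\dots,-2).
\]
The sphere $B_n$ bounds the one with central weight $-1$ and legs
\[
(-3),\qquad(-3,-n-1,-4),\qquad(-4,-2,\dots,-2).
\]
In both cases the third leg contains $n-1$ vertices of weight $-2$, and the signature is $-n-5$. Take the first, third, \dots, last of these $n-1$ vertices. For $A_n$, add the vertex of the first leg and the end vertex of the second leg. For $B_n$, add the central vertex and the end vertex of the second leg. In each case the chosen vertices are pairwise non-adjacent, and their sum is characteristic with square $-n-5$. So the Neumann--Siebenmann invariant \cite{Neumann} vanishes, and hence so does $\mu$.
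\end{proof}

\section{Handle decompositions}\label{handles}

The construction of $W$ gives a handle decomposition of it. The fiber of $V$ consists of a 0-handle and three 1-handles, which we choose to represent $a=\sigma_0$, $b=\sigma_1$ and $c=\sigma_2$. After an isotopy, the monodromy fixes a base point and induces conjugation by $g$. Forming the mapping torus adds a 1-handle representing $g$ and three 2-handles. One more 2-handle is attached along $\gamma$. Thus $W$ has one 0-handle, four 1-handles, four 2-handles, and no 3-handles.

\begin{proposition}
The product $W\times[0,1]$ is diffeomorphic to $D^5$. In particular, $\Sigma(2,9,29)$ embeds smoothly in $S^4$.
\end{proposition}

\begin{proof}
The handles above give the presentation
\[
\langle a,b,c,g\mid gag^{-1}b^{-1},\ \ gbg^{-1}c^{-1},\ \ gcg^{-1}c^{-1}a,\ \ w\rangle,
\]
where $w$ is conjugate to $a^2g^{-1}$ modulo the first three relators. Multiplying by conjugates of those relators and conjugating, we may replace $w$ by $a^2g^{-1}$. Use this relator to eliminate $g$. The first two relators then eliminate $b$ and $c$, setting both equal to $a$, and the third relator becomes $a$. So the presentation is trivialized by Andrews--Curtis moves.

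A 5-dimensional handlebody with handles of index at most two and with such a presentation is a ball \cite{AC}. This applies to $W\times[0,1]$. Its boundary is the double of $W$, which is therefore $S^4$ and contains $\partial W$.
\end{proof}

\end{document}
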